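\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bD}{\mathbb D}
\newcommand{\e}{\epsilon}
\newcommand{\dl}{\delta}
\newcommand{\Dl}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}
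\title[An expanding disc and Leray's method]
{Vanishing viscosity limit in an expanding disc and a counterexample for Leray's method of invading domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that Leray's method of invading domains for the 2D stationary Navier--Stokes equations can produce a solution with the wrong velocity at infinity. The invading domains are the dilates of one fixed, off-centre disc, and the velocity is zero on their boundaries. In the whole plane, for every compactly supported force with resultant $F\ne0$ and small viscosity $\nu$, we obtain Leray solutions tending to $c/\nu$, where $c$ ranges over any given compact subset of $\{4\pi|c|^2<F\cdot c\}$. Outside any smooth simply connected obstacle, and without a force, the method fails for an open set of boundary data with zero flux. Both results come from a vanishing viscosity theorem in a disc with a wall at rest, which allows large non-symmetric forces and is uniform as the disc expands. The limiting Prandtl--Batchelor flow is a rigid rotation surrounded by a Taylor--Couette flow, and the force is located on the interface.
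\end{abstract}

\maketitle

\section{Introduction}

We study the stationary Navier--Stokes equations for a plane fluid at rest at infinity,
\begin{equation}\label{ns}
\left\{
\begin{array}{ll}
U\cdot\na U+\na P-\nu\Dl U=f,\quad \na\cdot U=0 &\text{in }\mathcal E,\\[3pt]
U=a&\text{on }\p\mathcal E,\\[3pt]
U(X)\to0&\text{as }|X|\to\infty.
\end{array}\right.
\end{equation}
Here $\mathcal E$ is either $\bR^2$, in which case the second line is absent, or the exterior of a compact obstacle $K$. The force $f$ has compact support, and $a$ has zero flux. The method of Leray \cite{Leray} moves the condition at infinity to the boundary of a large domain. Let $D$ be an open disc containing the origin and let $D_R=RD$. The discs $D_R$ increase to $\bR^2$, and one solves
\begin{equation}\label{nsR}
\left\{
\begin{array}{ll}
U_R\cdot\na U_R+\na P_R-\nu\Dl U_R=f,\quad \na\cdot U_R=0 &\text{in }\mathcal E\cap D_R,\\[3pt]
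U_R=a\ \text{ on }\p\mathcal E,\qquad U_R=0\ \text{ on }\p D_R.
\end{array}\right.
\end{equation}
A local limit $U$ of solutions $U_R$ with bounded Dirichlet integrals is called a Leray solution. It satisfies the first two lines of \eqref{ns}, and it converges uniformly to some constant vector at infinity \cite{GW,Amick,KPR1}. Whether this vector has to be the prescribed one is a question that goes back to \cite{Leray}. Our main results show that it does not.

\begin{theorem}\label{thplane}
Let $\mathcal E=\bR^2$, and let $f\in L^2(\bR^2)$ have compact support and resultant $F=\int f\neq0$. Let $\mathcal C$ be a compact subset of the open disc
\[
\{c\in\bR^2:\ 4\pi|c|^2<F\cdot c\}.
\]
There is $\nu_0>0$ with the following property. For $0<\nu\le\nu_0$ and $c\in\mathcal C$, let $D$ be the disc of radius $1$ with centre $r_0c^\perp/|c|$, where $r_0=(1-4\pi|c|^2/(F\cdot c))^{1/2}$. Then for all large $R$ the system \eqref{nsR} has a solution $U_R$ such that $\sup_R\|\na U_R\|_{L^2}<\infty$ and $U_R\to U$ in $H^1_{\rm loc}$ as $R\to\infty$, and
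\[
\lim_{|X|\to\infty}U(X)=\frac c\nu\neq0 .
\]
\end{theorem}

\begin{theorem}\label{thext}
Let $K$ be the closure of a smooth, bounded, simply connected domain. Let $\mathcal E=\bR^2\setminus K$, $f=0$ and $\nu>0$. There are a disc $D\ni0$ and a non-empty open subset $\mathcal U$ of
\[
Y=\Big\{a\in H^{3/2}(\p K):\ \int_{\p K}a\cdot n=0\Big\}
\]
with the following property. For $a\in\mathcal U$ and all large $R$, the system \eqref{nsR} has a solution $U_R$ such that $\sup_R\|\na U_R\|_{L^2}<\infty$ and $U_R\to U$ in $H^1_{\rm loc}(\overline{\mathcal E})$, and the limit of $U$ at infinity is not zero.
\end{theorem}

\begin{remark}
In particular, one force has a continuum of Leray solutions, and their velocities at infinity remember the position of the force inside the invading discs. It is essential for our proof that $D$ is not centred at the origin. The question is usually posed for concentric discs, and that case is not settled here. Neither is the case of a non-zero prescribed velocity. We also do not claim that \eqref{ns} has no solution for these data.
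\end{remark}

Both theorems come from a vanishing viscosity limit. Write $D=\bD-x_0$, where $\bD$ is the unit disc, and set
\begin{equation}\label{scaling}
x=x_0+\frac XR,\qquad u(x)=\nu U_R(X),\qquad g(x)=R^2f(X),\qquad \e=\frac{\nu^2}{R}.
\end{equation}
For $\mathcal E=\bR^2$ the system \eqref{nsR} becomes
\begin{equation}\label{nsdisc}
u\cdot\na u+\na p-\e\Dl u=\e g,\quad \na\cdot u=0\quad\text{in }\bD,\qquad u|_{\p\bD}=0.
\end{equation}
Every circular flow $\Om(r)x^\perp$, with $r=|x|$, solves the Euler equations. The Prandtl--Batchelor principle selects $\Om$ by balancing the viscous torque on each circle with the torque of the force inside it. This gives
\begin{equation}\label{Omg}
\Om_g(r)=\int_r^1\frac{\mathcal T(s)}{2\pi s^3}\,ds,\qquad \mathcal T(s)=\int_{|x|<s}g\cdot x^\perp\,dx .
\end{equation}

\begin{theorem}\label{thdisc}
Let $0<d<\frac12$ and $M\ge1$. There are $\kappa_0,C>0$, depending only on $d$ and $M$, such that the following holds. Assume that $g\in L^2(\bD)$ and $\e>0$ satisfy
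\begin{equation}\label{hyp}
\begin{gathered}
\operatorname{supp}g\subset\{d\le r\le1-d\},\qquad \|g\|_{L^1}\le M,\qquad \Om_g(r)\ge\frac{1-r}{M},\\
\kappa:=\e\,(1+\|g\|_{L^2})\le\kappa_0 .
\end{gathered}
\end{equation}
Then \eqref{nsdisc} has a solution $u$ with
\[
\|\na(u-\Om_gx^\perp)\|_{L^2}\le C\kappa^{1/20},\qquad \|u-\Om_gx^\perp\|_{L^2}\le C\e^{1/5}.
\]
\end{theorem}

\begin{remark}
The force need not be close to a circular one, and it may concentrate at the viscous scale. Under \eqref{scaling} we have $\kappa=\nu^2(R^{-1}+\|f\|_{L^2})$, so the theorem is uniform in $R$. As $R\to\infty$, $g$ tends to the point force $F\dl_{x_0}$ and
\begin{equation}\label{rankine}
\Om_g(r)\to\frac{F\cdot x_0^\perp}{4\pi}\Big(\frac1{\max(r,|x_0|)^2}-1\Big).
\end{equation}
This is a rigid rotation for $r<|x_0|$ and a Taylor--Couette flow for $r>|x_0|$. Its velocity at $x_0$ does not depend on $R$, and it becomes the velocity at infinity of the Leray solution.
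\end{remark}

For the Stokes equations, the failure of the invading domain method is the Stokes paradox. For the Navier--Stokes equations, the results known to us all point the other way. Finn and Smith \cite{FS} solved the exterior problem at small Reynolds number by another method. Leray solutions of the obstacle problem are non-trivial by Amick \cite{Amick} in the symmetric case, and by Korobkov, Pileckas and Russo \cite{KPR2} in general. Korobkov and Ren \cite{KR1} proved that they attain the prescribed velocity at small Reynolds number. In the whole plane, Guillod, Korobkov and Ren \cite{GKR} constructed Leray solutions for every compactly supported force. They identified the limit in two cases: when the prescribed velocity is large compared with the force, and when both the prescribed velocity and the resultant vanish. These works use concentric discs. See \cite{KR2,KZ} for the underlying velocity estimates and for the general question. Guillod and Wittwer \cite{GuW} obtained infinitely many solutions for forces with zero resultant, from a modified scheme that prescribes a local mean value. We know of no earlier example in which solutions of the unmodified problems \eqref{nsR} converge to a flow with the wrong limit.

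The selection of Euler flows with closed streamlines goes back to Prandtl \cite{Prandtl} and Batchelor \cite{Batchelor}; see \cite{DIN,GXX} for recent work. Fei, Gao, Lin and Tao \cite{FGLT1,FGLT2} constructed the corresponding Navier--Stokes flows in a disc and in an annulus, for wall velocities close to a rotation. Fei, Pan and Zhao \cite{FPZ} allowed a wall at rest, and Pan and Zhao \cite{PZ} applied the theory to the exterior problem for a rotating disc. Our starting point is the paper of Pan, Zhao and Zhao \cite{PZZ}, who justify a Taylor--Couette limit with one wall at rest, uniformly in the radius of an expanding annulus. We take from \cite{FPZ,PZZ} the thickness $\e^{1/3}$ of the layer at a resting wall, and the scheme of pairing an energy estimate with a positivity estimate while treating the zero frequency separately. Testing with the quotient of the stream function by the background velocity is an idea from \cite{GN,GI,GZ}.

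We now describe the proof. It uses no higher order expansion.

\smallskip
{\bf\noindent Linear estimates.}
We linearize around a slightly smoothed version $\Om x^\perp$ of the flow \eqref{Omg} and estimate each angular frequency $k$. The test function is $\phi/(\Om+\eta(\e/|k|)^{1/3})$, where $\phi$ is the stream function. The small shift $\eta$ removes a logarithmic divergence at the wall. For $|k|=1$ the inviscid operator has a kernel, given by translations of the vortex, and this kernel is controlled through the wall layer.

\smallskip
{\bf\noindent Nonlinear estimates.}
Near the force, the flow has a wake and varies on all scales between $\e$ and $1$. We use an $H^1$ norm with the weight $\max\{1,(\e|k|)^{-1/5}\}$, in which the quadratic term is bounded uniformly in $\e$. The exponent must exceed $1/6$ to control the translations, and it must be less than $1/4$ to admit the wake. Near the wall we gain one angular derivative through a second weight, which depends on $r$. Near the centre we show that the vorticity is constant up to any power of $\e$.

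\smallskip
{\bf\noindent Existence and the limit $R\to\infty$.}
Degree theory gives a solution, and the uniform bounds identify its local limit. For Theorem \ref{thext} we place a force inside the obstacle and adjust it so that the trace on $\p K$ does not depend on $R$.

\smallskip
We write $x^\perp=(-x_2,x_1)$, $\na^\perp=(-\p_2,\p_1)$ and $\la k\ra=\max\{1,|k|\}$. The norm and the Hermitian product of $L^2$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. The notation $A\ls B$ means $A\le CB$, and $A\approx B$ means $A\ls B\ls A$. In Sections \ref{sec2}--\ref{sec5} the constants depend only on $d$ and $M$. We freely use interior and boundary regularity for the Stokes system, and the homotopy, excision and product properties of the Leray--Schauder degree \cite{Deimling}.

Section \ref{sec2} contains the error equations and some Hardy inequalities. The linear estimates are proved in Section \ref{sec3} and the nonlinear ones in Section \ref{sec4}. Theorem \ref{thdisc} is proved in Section \ref{sec5}, and Theorems \ref{thplane} and \ref{thext} in Section \ref{sec6}.

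\section{Preliminary}\label{sec2}

In Sections \ref{sec2}--\ref{sec5} we assume \eqref{hyp} with $\kappa_0$ small. Note that $\e\le\kappa$. We set
\[
y=1-r,\qquad \rho=d/8,\qquad I=\{7\rho\le r\le1-7\rho\},\qquad B_s=\{r<s\}.
\]
A function has frequency $k$ if it has the form $q(r)e^{ik\theta}$. A vector field $v$ has frequency $k$ if its polar components $v^r,v^\theta$ do. The moduli of such objects and of their Cartesian derivatives depend only on $r$, and
\begin{equation}\label{freq}
|k||q|\le|\na q|,\qquad |\p_\theta v|\le2\la k\ra|v|,\qquad |k||v|\le2|\na v|\quad\text{if }|k|\ge2 .
\end{equation}
Indeed, the Cartesian components of $v$ have frequencies $k\pm1$. For the unknowns $w,\phi,\om$ below, a subscript $k$ denotes the part of frequency $k$, and $w_{\ne}=w-w_0$.

\subsection{The reference flow and the error equations}

The function $\mathcal T$ in \eqref{Omg} vanishes for $r\le d$, is constant for $r\ge1-d$, and has total variation at most $M$. Define $\Om$ by \eqref{Omg}, with $\mathcal T$ replaced by its mollification at scale $\e^{1/2}\le\rho/2$. Then $\Om$ is constant for $r\le7\rho$. For $r\ge1-7\rho$ it equals $\Om_g$, which is a multiple of $r^{-2}-1$ there. Moreover
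\begin{equation}\label{Om}
\Om\approx y,\qquad \|\na\Om\|_{L^\infty}+\|\na^2\Om\|_{L^1}\ls1,\qquad \|\na^2\Om\|\ls\e^{-1/4},\qquad \|\Om'-\Om_g'\|\ls\e^{1/4}.
\end{equation}
The flow $\Om x^\perp$ solves \eqref{nsdisc} with the circular force $g^*=-\Dl(\Om x^\perp)$. Its vorticity is $W=2\Om+r\Om'$.

For $t\in[0,1]$, let $u=\Om x^\perp+w$ solve \eqref{nsdisc} with the force $g_t=(1-t)g^*+tg$. Write $w=\na^\perp\phi$ with $\phi\in H^2_0(\bD)$, and $w_0=\Theta(r)x^\perp$. For $k\ne0$ and every $q\in H^2_0$ of frequency $k$,
\begin{equation}\label{errk}
\la\cL\phi_k,q\ra=\la\e tg-w\cdot\na w,\na^\perp q\ra,\qquad 
\cL\phi:=\e\Dl^2\phi-\p_\theta\Big(\Om\Dl\phi-\frac{W'}r\phi\Big).
\end{equation}
The balance of angular momentum in $B_r$ gives the equation for the zero frequency,
\begin{equation}\label{err0}
r\Theta'=\e^{-1}(w^rw^\theta)_0+t\,r(\Om_g-\Om)',\qquad \Theta(1)=0 .
\end{equation}

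\subsection{Hardy inequalities}

Let $\eta\in(0,1)$. For $k\ne0$ put
\[
\dl_k=(\e/|k|)^{1/3},\qquad \Om_k=\Om+\eta\dl_k .
\]
For $q\in H^2_0(\bD)$ of frequency $k$, define $\|q\|_k^2=\cA+\cB$, where
\[
\cA=\int_\bD\Om_k|\na^2q|^2,\qquad 
\cB=\dl_k^{-3}\int_\bD\Om_k^2\Big(\Big|\p_rq-\frac qr\Big|^2+(k^2-1)\frac{|q|^2}{r^2}\Big).
\]

\begin{lemma}\label{lemhardy}
Let $\dl=\dl_k$. There is $\alpha\in\mathbb C$, with $\alpha=0$ if $|k|\ge2$, such that $\tilde q=q-\alpha re^{ik\theta}$ satisfies
\begin{gather}
\|\tilde q\|+\|\Om_k\na\tilde q\|\ls\dl^{3/2}\cB^{1/2},\label{h1}\\
\|\na\tilde q\|^2\ls\dl\,(\Lambda\cA+\Lambda^{-2}\cB)\qquad\text{for }1\le\Lambda\le\dl^{-1},\label{h2}\\
|\alpha|+\|\Om_k^{1/2}\na\tilde q\|+\|\na q\|_{L^1}+\sup_{r\ge\rho}|q|\ls\dl\|q\|_k .\label{h3}
\end{gather}
The constants do not depend on $\eta$.
\end{lemma}

\begin{proof}
Hardy's inequality $\int_0^\infty|h|^2dy\le4\int_0^\infty y^2|h'|^2dy$, applied after a cut-off at distance $s$ from the wall, gives
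\begin{equation}\label{hardy}
\|h\|^2\ls\int_{\{y<s\}}y^2|\na h|^2+s^{-2}\|yh\|^2,\qquad 0<s\le1 .
\end{equation}
If $|k|\ge2$, the bracket in $\cB$ is comparable to $|\na q|^2$. So \eqref{h1} follows from \eqref{hardy} with $s=1$ and \eqref{freq}. If $|k|=1$, write $q=r\,h(r)e^{ik\theta}$ and take $\alpha=h(1/2)$. Then $\dl^3\cB=2\pi\int_0^1\Om_k^2r^3|h'|^2dr$. Hardy's inequality on $(0,\frac12)$ and on $(\frac12,1)$ gives $\int_0^1r|h-\alpha|^2dr\ls\int_0^1r^3y^2|h'|^2dr$, and \eqref{h1} follows again.

In all cases $\na^2\tilde q=\na^2q$. Hence \eqref{hardy} for $\na\tilde q$ with $s=\Lambda\dl$ gives \eqref{h2}. By \eqref{h1} and \eqref{h2} with $\Lambda=1$,
\[
\|\Om_k^{1/2}\na\tilde q\|^2\le\|\Om_k\na\tilde q\|\|\na\tilde q\|\ls\dl^2\|q\|_k^2,\qquad
\|\na\tilde q\|_{L^1}\ls\dl^{1/2}\|\na\tilde q\|+\dl^{-1/2}\|y\na\tilde q\|\ls\dl\|q\|_k .
\]
For $|k|=1$, $|\tilde q|$ equals $0$ at $r=\frac12$ and $|\alpha|$ at $r=1$, so $|\alpha|\ls\|\na\tilde q\|_{L^1}$. Finally $\sup_{r\ge\rho}|q|\ls\|\na q\|_{L^1}$, because $q$ vanishes at $r=1$.
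\end{proof}

\section{Stability estimates of the linear error equations}\label{sec3}

Fix a smooth function $\zeta(r)\in[0,1]$ that vanishes on $I$ and equals $1$ for $r\le6\rho$ and for $r\ge1-6\rho$. For $\sigma\in(0,1)$ let
\[
m_k(r)=1+\sigma(\la k\ra-1)\zeta(r).
\]

\begin{proposition}\label{proplin}
There are $\eta,\sigma\in(0,1)$ such that for small $\e$, every $k\ne0$ and every $q\in H^2_0(\bD)$ of frequency $k$,
\[
\e\|q\|_k^2\ls\big|\la\cL(\Om_kq/m_k),\,m_kq\ra\big| .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{proplin}}
Write $\dl=\dl_k$, $E=\|q\|_k$ and $\varphi=\Om_kq$. We first treat the case $m_k=1$, with constants independent of $\eta$.

{\noindent\bf The inviscid term.} Since $\Dl\Om-W'/r=-2\Om'/r$, we have
\[
\Om_k\Dl\varphi-\frac{W'}r\varphi=\na\cdot(\Om_k^2\na q)-\frac{(\Om_k^2)'}{r}q .
\]
After an integration by parts, the product of this function with $q$ equals $-\dl^3\cB$. As $\Om=\Om_k-\eta\dl$ and $|k|\dl^3=\e$, it follows that
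\begin{equation}\label{identity}
\e^{-1}\la\cL\varphi,q\ra=J_1+i\,\mathrm{sgn}(k)\,(\cB-J_2),\qquad J_1=\la\Dl\varphi,\Dl q\ra,\quad J_2=\eta\dl^{-2}\la\na\varphi,\na q\ra .
\end{equation}
By \eqref{h3}, and because $\Om'=0$ in $B_\rho$,
\[
|J_2|\ls\eta\dl^{-2}\Big(\|\Om_k^{1/2}\na q\|^2+\sup_{r\ge\rho}|q|\,\|\na q\|_{L^1}\Big)\ls\eta E^2 .
\]

{\noindent\bf The viscous term.} We have
\[
J_1=\int\Om_k|\Dl q|^2+2\int(\na\Om\cdot\na q)\Dl\bar q+\int\Dl\Om\,q\Dl\bar q .
\]
Since $q\in H^2_0$, integration by parts gives
\begin{align*}
\int\Om_k|\Dl q|^2&=\cA+\int\big(\na^2\Om(\na q,\na\bar q)-\Dl\Om|\na q|^2\big),\\
2\,\mathrm{Re}\int(\na\Om\cdot\na q)\Dl\bar q&=\int\big(\Dl\Om|\na q|^2-2\na^2\Om(\na q,\na\bar q)\big).
\end{align*}
We claim that
\begin{equation}\label{curv}
\int|\na^2\Om|\big(|\na q|^2+|q||\na^2q|\big)\ls\e^{1/12}E^2 .
\end{equation}
Lemma \ref{lemhardy} gives $\|\na q\|\ls\e^{1/6}E$ and $\sup_I|q|\ls\e^{1/3}E$. By one-dimensional interpolation, $\sup_I|\na q|^2\ls\e^{1/6}E^2$. With \eqref{Om}, these bounds prove the claim on $I$. For $r>1-7\rho$ we use $|\na^2\Om|\ls1$ and $|q|\ls y^{1/2}\|\na q\|$. For $r<7\rho$ the integrand vanishes. This proves \eqref{curv}.

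Let $Q=\e^{-1}|\la\cL\varphi,q\ra|$. The real part of \eqref{identity} gives the energy estimate
\begin{equation}\label{energy}
\cA\ls Q+(\eta+\e^{1/12})E^2 .
\end{equation}
The imaginary part gives $\cB\ls Q+(\eta+\e^{1/12})E^2+\int|\na q||\na^2q|$. Since $\Om_k\ge\eta\dl$, \eqref{h2} and \eqref{h3} yield
\[
\int|\na q||\na^2q|\le(\eta\dl)^{-1/2}\|\na q\|\cA^{1/2}\ls\eta^{-1/2}\big(\Lambda^{1/2}\cA+\Lambda^{-1}\cA^{1/2}\cB^{1/2}+\e^{1/6}E^2\big).
\]
Take $\Lambda=\eta^{-1/5}$. Young's inequality gives the positivity estimate
\[
\cB\ls Q+\eta^{-3/5}\cA+(\eta+\eta^{-1/2}\e^{1/12})E^2 .
\]
Together with \eqref{energy},
\[
E^2\ls\eta^{-3/5}Q+\big(\eta^{2/5}+\eta^{-3/5}\e^{1/12}\big)E^2 .
\]
We fix $\eta$ small and then take $\e$ small. This gives $E^2\ls Q$.

{\noindent\bf The weight.} We may assume $|k|\ge2$. Put $m=m_k$, $R_1=m\Dl(\varphi/m)-\Dl\varphi$ and $R_2=m^{-1}\Dl(mq)-\Dl q$. Then
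\[
\la\cL(\varphi/m),mq\ra-\la\cL\varphi,q\ra=\e\big(\la R_1,\Dl q\ra+\la\Dl\varphi,R_2\ra+\la R_1,R_2\ra\big)-ik\la\Om R_1,q\ra .
\]
The functions $R_1,R_2$ are supported in $\operatorname{supp}\zeta'$, where $\Om\approx1$ and $|\na^2\Om|\ls1$. There $|m'|+|m''|\ls\sigma|k|$, so \eqref{freq} gives
\[
|R_1|+|R_2|\ls\sigma|k||\na q|\ls\sigma|\na^2q|,\qquad |\Dl\varphi|\ls|\na^2q| .
\]
Thus the difference of the two forms is $O(\sigma\e E^2)$. It is absorbed when $\sigma$ is small. \qed

\subsection{The energy and the bounds it implies}

From now on $\eta$ and $\sigma$ are fixed. Thus $\Om_1\approx y+\e^{1/3}$, and $m_k\approx\la k\ra$ where $\zeta=1$. For the error $w$ define
\[
q_k=m_k\phi_k/\Om_k,\quad E_k=\|q_k\|_k\quad(k\ne0),\qquad E_0=\|\Om_1^{-1/2}r\Theta'\|,
\]
and
\begin{equation}\label{defN}
\cN^2=\sum_{k\in\mathbb Z}\mu_k^2E_k^2,\qquad \mu_k=\max\{1,(\e\la k\ra)^{-1/5}\}.
\end{equation}
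We will see in Section \ref{sec5} that $\cN$ is finite. Let $z_k=\na^\perp(m_k\tilde q_k)$, with $\tilde q_k$ from Lemma \ref{lemhardy}. This field equals $\na^\perp(m_kq_k)$ if $|k|\ge2$. If $|k|=1$, the two differ by a constant vector of size $O(\e^{1/3}E_k)$. Since $\int w\cdot\na w=0$, Proposition \ref{proplin} and \eqref{errk} give
\begin{equation}\label{main}
E_k^2\ls t\,|\la g,\na^\perp(m_kq_k)\ra|+\e^{-1}|\la w\cdot\na w,z_k\ra|,\qquad k\ne0 .
\end{equation}

Set $\gamma_k=(|k|+\e k^2)^{-1/2}$ for $k\ne0$. Let $\beta_k=\gamma_k$ for $|k|\ge2$, and $\beta_k=\e^{-1/6}$ for $|k|\le1$. A direct computation shows that
\begin{equation}\label{weights}
\sum_k\frac{\beta_k^2}{\mu_k^2}\ls\e^{1/15}+\sum_{2\le k\le1/\e}\frac{(\e k)^{2/5}}k+\sum_{k>1/\e}\frac1{\e k^2}\ls1,
\qquad \frac{\beta_k}{\mu_k^2}\ \text{ is non-increasing in }|k| .
\end{equation}

\begin{lemma}\label{lemvel}
The following estimates hold, the pointwise ones for $r\ge\rho$. For all $k$,
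\begin{equation}\label{w1}
\|m_k\Om_1^{-1/2}\na w_k\|\ls E_k,\qquad m_k|w_k|\ls(y\Om_1)^{1/2}E_k .
\end{equation}
For $k\ne0$,
\begin{gather}
\|m_kw_k\|\ls\e^{1/2}\beta_kE_k,\qquad m_k|w_k|\ls(\e^{1/2}\beta_k)^{1/2}E_k,\label{w2}\\
m_k|w_k^r|\ls\e^{1/2}\beta_k\min\{|k|^{1/2},|k|y^{1/2}\}E_k,\label{w3}\\
\|y^{1/2}\na z_k/m_k\|\ls E_k,\qquad \|yz_k/m_k\|\ls\e^{1/2}\gamma_kE_k,\label{z1}\\
\|(y\Om_1)^{1/2}z_k/m_k\|\ls\min\{\e^{1/2},\e^{5/12}|k|^{-1/2}\}E_k .\label{z2}
\end{gather}
\end{lemma}

\begin{proof}
Let $k\ne0$ and $q=q_k$. By \eqref{freq},
\begin{gather*}
m_k|w_k|\ls\Om_k|\na q|+|q|,\qquad m_k|\na w_k|\ls\Om_k|\na^2q|+|\na q|+|\na^2\Om||q|,\\
|z_k|\ls m_k|\na\tilde q|,\qquad |\na z_k|\ls m_k|\na^2q| .
\end{gather*}
We have $\Om_k\le\Om_1$, $\|\na q\|\ls\e^{1/6}E_k$ and $\|q\na^2\Om\|_{L^2(I)}\ls\e^{1/12}E_k$. This gives the first bound in \eqref{w1}. For $k=0$ that bound follows from $\Theta(1)=0$ and Hardy's inequality. The second bound in \eqref{w1} follows by integrating from the wall, because $|\p_r(m_kw_k)|\ls m_k|\na w_k|$.

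Note that $\e^{1/2}\gamma_k\approx\min\{\dl_k^{3/2},|k|^{-1}\}$. So \eqref{z1} and the first bound in \eqref{w2} follow from \eqref{h1}, \eqref{freq} and $|\alpha|\ls\e^{1/3}E_k$. A function $h$ of one frequency that vanishes at the wall satisfies, for $r\ge\rho$,
\[
|h|^2\ls\|h\|\,\|\p_rh\|_{L^2(r>\rho)},\qquad |h|\ls y^{1/2}\|\p_rh\|_{L^2(r>\rho)} .
\]
This gives the second bound in \eqref{w2}. It also gives \eqref{w3}, since $|\p_r(m_kw^r_k)|\ls|k|m_k|w_k|$ by incompressibility.

Finally, $(y\Om_1)^{1/2}\ls y+\e^{1/6}y^{1/2}$, and $\|y^{1/2}\na\tilde q\|\ls\min\{\dl_k,|k|^{-1}\}E_k$ by \eqref{h3} and \eqref{freq}. This minimum is at most $\e^{1/3}$ and at most $\e^{1/4}|k|^{-1/2}$, which proves \eqref{z2}.
\end{proof}

Summing over $k$ and using \eqref{weights}, we obtain
\begin{equation}\label{global}
\|\na w\|\ls\cN,\qquad \|\na w_0\|\ls\e^{1/5}\cN,\qquad \|w_{\ne}\|\ls\e^{8/15}\cN,\qquad \sum_{k\ne0}\|w_k\|\ls\e^{1/2}\cN .
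\end{equation}

\section{Estimates of the force and of the nonlinear terms}\label{sec4}

The aim of this section is the following a priori estimate.

\begin{proposition}\label{propapriori}
There is $N_0>0$ such that, for $t\in[0,1]$, every solution with force $g_t$ and $\cN\le N_0$ satisfies $\cN\ls t\kappa^{1/20}$.
\end{proposition}

\subsection{The force}

\begin{lemma}\label{lemforce}
We have $\sum_{k\ne0}\mu_k^2|\la g,\na^\perp(m_kq_k)\ra|\ls\kappa^{1/20}\cN$.
\end{lemma}

\begin{proof}
On $I$ we have $m_k=1$. By \eqref{z1} and interpolation, $\sup_I|\na q_k|\ls(\e/|k|)^{1/4}E_k$. Let $L=\kappa/\e=1+\|g\|$. For $|k|\le L$ we use $\|g\|_{L^1}\le M$. For $|k|>L$ we use $\|\na q_k\|_{L^2(I)}\ls(\e/L)^{1/2}E_k$, the bound $\mu_k\le\kappa^{-1/5}$ and Parseval's identity. The sum is therefore at most a constant times
\[
\Big(\sum_{1\le k\le L}(\e k)^{-2/5}(\e/k)^{1/2}\Big)^{1/2}\cN+\kappa^{-1/5}(\e/L)^{1/2}L\,\cN\ls(\kappa^{1/20}+\kappa^{3/10})\cN .\qedhere
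\]
\end{proof}

\subsection{The core of the vortex}

\begin{lemma}\label{lemcore}
Let $\om=\Dl\phi$. If $\cN$ is small, then
\[
\|\na\om\|_{H^2(B_{3\rho})}\ls\e\cN,\qquad \|w\|_{C^2(B_{2\rho})}\ls\e^{1/5}\cN,\qquad \|w_{\ne}\|_{C^2(B_{2\rho})}\ls\e^{8/15}\cN .
\]
\end{lemma}

\begin{proof}
In $B_{6\rho}$ there is no force and $\Om$ is constant. So $w$ is smooth there, and
\begin{equation}\label{vort}
u\cdot\na\om=(\Om+w^\theta/r)\p_\theta\om+w^r\p_r\om=\e\Dl\om .
\end{equation}
For $\rho\le r\le6\rho$ we have $m_k\approx\la k\ra$. Hence \eqref{w1}, \eqref{w3} and \eqref{weights} give $|w|\ls\cN$ and $|w^r|\ls\e^{1/2}\cN$ there. In particular $\Om+w^\theta/r\approx1$.

Let $\chi(r)$ be a cut-off supported in $(3\rho,6\rho)$, and put $Q=\cN\|\chi\na\om\|+\e^{1/2}\|\chi'\na\om\|$. We test \eqref{vort} with $\chi^2\p_\theta\om$. Since $\int\chi^2\na\om\cdot\na\p_\theta\om=0$, we get
\[
\|\chi\om_{\ne}\|\le\|\chi\p_\theta\om\|\ls\e^{1/2}Q .
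\]
Testing with $\chi^2\om_{\ne}$ now gives $\e\|\chi\na\om_{\ne}\|^2\ls\e Q^2$. Integrating \eqref{vort} over $B_r$ gives $\e\om_0'=(w^r\om_{\ne})_0$, so $\|\chi\na\om_0\|\ls\cN Q$. Thus $\|\chi\na\om\|\ls Q$, and for small $\cN$,
\begin{equation}\label{gain}
\|\chi\na\om\|\ls\e^{1/2}\|\chi'\na\om\| .
\end{equation}

Next let $\chi$ be a cut-off supported in $B_{6\rho}$, with $\chi'$ supported in $(3\rho,6\rho)$, and let $b$ be a constant. Testing \eqref{vort} with $\chi^2(\om-b)$ gives
\begin{equation}\label{cacc}
\|\chi\na\om\|\le C_\chi\e^{-1/2}\|\om-b\|_{L^2(\operatorname{supp}\chi')} .
\end{equation}
We start from \eqref{cacc} with $b=0$ and apply \eqref{gain} on eight nested annuli. This gives $\|\na\om\|_{L^2(4\rho<r<5\rho)}\ls\e^{7/2}\cN$. We then use \eqref{cacc} with $b$ equal to the mean of $\om$ on this annulus, and obtain $\|\na\om\|_{L^2(B_{4\rho})}\ls\e^3\cN$.

Since $\Dl w=\na^\perp\om$, the field $u$ is bounded in $H^2_{\rm loc}(B_{4\rho})$. Two applications of interior regularity to $\Dl\om=\e^{-1}u\cdot\na\om$ give the first claim. The other two follow from interior regularity for $\Dl w=\na^\perp\om$ and $\Dl w_{\ne}=\na^\perp\om_{\ne}$, together with \eqref{global}.
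\end{proof}

\subsection{The non-zero frequencies}

\begin{lemma}\label{lemnonzero}
If $\cN$ is small, then $\e^{-1}\sum_{k\ne0}\mu_k^2|\la w\cdot\na w,z_k\ra|\ls\cN^3$.
\end{lemma}

\begin{proof}
Let $\chi(r)$ be a cut-off supported in $B_{2\rho}$ and equal to $1$ on $B_\rho$.

{\noindent\bf The core.} Let $h=\chi w\cdot\na w$. By Lemma \ref{lemcore}, $\|h_{\ne}\|_{H^1}\ls\e^{11/15}\cN^2$. By \eqref{z1}, $\|z_k\|_{L^2(B_{2\rho})}\ls\e^{1/2}|k|E_k$. Since $\mu_k\le\e^{-1/5}$, the contribution of $h$ is $O(\e^{1/30}\cN^3)$.

It remains to estimate
\[
T_{jl}=\la(1-\chi)w_j\cdot\na w_l,z_k\ra,\qquad k=j+l\ne0 .
\]
If $|l|\le|k|$, put $(v,v')=(w_l,z_k)$. If $|l|>|k|$, integrate by parts and put $(v,v')=(z_k,w_l)$. In both cases the derivative falls on the factor of lower frequency. Let $n=\min\{|k|,|l|\}$ and $n'=\max\{|k|,|l|\}$, so that $|j|\le2n'$. By \eqref{freq},
\begin{equation}\label{Tjl}
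|T_{jl}|\ls S_1+S_2,\qquad S_1=\int_{r>\rho}|w_j^r||\na v||v'|,\qquad S_2=\la n\ra\int_{r>\rho}|w_j||w_l||z_k| .
\end{equation}
Note that $S_1=0$ if $j=0$. In the next two steps we omit the factor $E_jE_lE_k$.

{\noindent\bf The region $\rho<r<1-\rho$.} Since $m_k\le2m_jm_l$, we may ignore the weights $m$ in Lemma \ref{lemvel}. All norms in this step are taken over this region. We have $\|\na v\|\ls1$. Also $\|v'\|\ls\e^{1/2}\gamma_{n'}$, because $v'=w_l$ occurs only for $|l|\ge2$. By \eqref{w3},
\begin{equation}\label{mid1}
S_1\ls\e\beta_j|j|^{1/2}\gamma_{n'}\ls\e\beta_j .
\end{equation}
Let $|l|\ge2$. Then $\|v\|\ls\e^{1/2}\gamma_n$, and $n\gamma_n\gamma_{n'}\le n'\gamma_{n'}^2\ls(1+\e|j|)^{-1}$. For $j\ne0$, \eqref{w2} gives
\begin{equation}\label{mid2}
S_2\ls\e\,\frac{(\e^{1/2}\beta_j)^{1/2}}{1+\e|j|}\ls\e\beta_j ,
\end{equation}
since $\e^{1/2}/\beta_j\le1+\e|j|$. For $j=0$, \eqref{w1} gives $S_2\ls\e$.

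Now let $|l|\le1$. If $j\ne0$, then $S_2\ls\|w_l\|_{L^\infty}\|w_j\|\|z_k\|\ls\e\beta_j$. If $j=0$, then $|l|=1$, and we exchange the roles of $j$ and $l$. Since $\beta_0=\beta_1$, we have $S_1+S_2\ls\e\beta_j$ in all cases.

{\noindent\bf The region $r>1-\rho$.} Here the weights are constant, and we also omit the factor $m_k/(m_jm_l)$. Put $Z=\|(y\Om_1)^{1/2}z_k\|$. If $|l|\le|k|$, then \eqref{w1}, \eqref{w3} and \eqref{z2} give
\[
S_1\le\|y^{-1/2}w_j^r\|_{L^\infty}\|\Om_1^{-1/2}\na w_l\|\,Z\ls\e^{1/2}|j|\beta_jZ\ls\e^{5/6} .
\]
We used $Z\ls\e^{1/2}$ for $|j|=1$, and $Z\ls\e^{5/12}|j|^{-1/2}$ for $|j|\ge2$. If $|l|>|k|$, then
\[
S_1\le\|y^{-1/2}w_j^r\|_{L^\infty}\|y^{1/2}\na z_k\|\|w_l\|\ls\e|j|\beta_j|l|^{-1/2}\ls\e^{5/6} .
\]
For $|l|\ge2$, the pointwise bound in \eqref{w1} for $w_j$ gives
\[
S_2\ls n\|w_l\|Z\ls\e^{11/12}n|kl|^{-1/2}\le\e^{11/12}.
\]
For $|l|\le1$, at least one of $j,l$ is non-zero. We bound that factor by $\e^{1/3}$ in $L^2$ and the other one by \eqref{w1}. This gives $S_2\ls\e^{1/3}Z\ls\e^{5/6}$.

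{\noindent\bf Summation.} Put $G_k=\mu_kE_k$. We have shown that
\[
\e^{-1}\mu_k^2|T_{jl}|\ls\Big(\frac{\beta_j\mu_k}{\mu_j\mu_l}+\e^{-1/6}\frac{\la k\ra\mu_k}{\la j\ra\mu_j\,\la l\ra\mu_l}\Big)G_jG_lG_k .
\]
If $|l|\le2|k|$, then $\mu_k\ls\mu_l$. Otherwise $|j|>|k|$ and $\mu_l\approx\mu_j$, and we use the monotonicity in \eqref{weights}. Hence
\begin{equation}\label{schur}
\frac{\beta_j\mu_k}{\mu_j\mu_l}\ls\frac{\beta_j}{\mu_j}+\frac{\beta_k}{\mu_k}.
\end{equation}
Also $\la k\ra\mu_k\ls\la j\ra\mu_j+\la l\ra\mu_l$. So the bracket is at most $C(\tau_j+\tau_l+\tau_k)$, where
\[
\tau_j=\frac{\beta_j}{\mu_j}+\e^{1/30}\la j\ra^{-4/5},\qquad \|\tau\|_{\ell^2}\ls1 .
\]
By the Cauchy--Schwarz inequality, the sum over $j,l$ is at most $C\|\tau G\|_{\ell^1}\|G\|_{\ell^2}^2\ls\cN^3$.
\end{proof}

\subsection{The zero frequency}

\begin{lemma}\label{lemzero}
If $\cN$ is small, then $\mu_0E_0\ls t\e^{1/20}+\e^{4/5}\cN+\cN^2$.
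\end{lemma}

\begin{proof}
Since $r^3\Theta'=\int_0^rs^2\om_0'(s)\,ds$, Lemma \ref{lemcore} gives $|r\Theta'|\ls\e\cN$ in $B_\rho$. For $r\ge\rho$ we use \eqref{err0}. The functions $\Om_k/m_k$ are real, so
\[
(w^rw^\theta)_0=\sum_{k\ne0}\frac kr\,\mathrm{Im}\big(\phi_k\p_r\bar\phi_k\big)
=\sum_{k\ne0}\frac kr\,\frac{\Om_k}{m_k}\,\mathrm{Im}\Big(\phi_k\Big(\p_r\bar q_k-\frac{\bar q_k}r\Big)\Big).
\]
Here $|k\phi_k|/r=|w^r_k|$. By \eqref{w3}, and since $m_k\approx|k|$ near the wall, $\Om_1^{-1/2}|w_k^r|\ls(\e|k|)^{1/2}\beta_kE_k$. By the definition of $\cB$, $\|\Om_k(\p_rq_k-q_k/r)\|\le(\e/|k|)^{1/2}E_k$. The function $(\Om_g-\Om)'$ is supported in $I$. Using \eqref{Om} and \eqref{weights}, we get
\[
E_0\ls\e\cN+t\e^{1/4}+\sum_{k\ne0}\beta_kE_k^2\le\e\cN+t\e^{1/4}+\e^{7/30}\cN^2 .
\]
It remains to multiply by $\mu_0=\e^{-1/5}$.
\end{proof}

{\bf\noindent Proof of Proposition \ref{propapriori}.}
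Multiply \eqref{main} by $\mu_k^2$ and sum over $k\neq0$. By Lemmas \ref{lemforce}, \ref{lemnonzero} and \ref{lemzero},
\[
\cN^2\ls\big(t\kappa^{1/20}+\e^{4/5}\cN+\cN^2\big)\cN .
\]
The last two terms are absorbed when $N_0$ and $\e$ are small. \qed

\section{Existence for the error equations and proof of Theorem \ref{thdisc}}\label{sec5}

Let $\mathcal W$ be the space of divergence-free fields in $W^{1,4}_0(\bD)$. Let $\cS:L^2\to\mathcal W$ be the solution operator of the Stokes system with unit viscosity; it is compact. The solutions of \eqref{nsdisc} are the zeros of
\begin{equation}\label{map}
u\mapsto u-\cS(g-\e^{-1}u\cdot\na u),
\end{equation}
which is a compact perturbation of the identity of $\mathcal W$. Let $\Sigma(g)$ be the set of solutions with $\cN<N_0$. The index of an isolated compact set of zeros is the degree on a neighbourhood whose closure contains no other zeros.

\begin{proposition}\label{propexist}
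Fix $\e$ and let $g$ range over the forces satisfying \eqref{hyp}. The set $\{(g,u):u\in\Sigma(g)\}$ is open and closed in the set of all pairs $(g,u)\in L^2\times\mathcal W$ that solve \eqref{nsdisc}. Each $\Sigma(g)$ has index $\pm1$, and its elements satisfy $\cN\ls\kappa^{1/20}$.
\end{proposition}

\begin{proof}
For fixed $\e$, the solutions with force $g_t$ are bounded in $H^2(\bD)$, by the energy identity and regularity. They are bounded in every $H^s(\bD\setminus I)$, because $g_t$ vanishes in a neighbourhood of $\overline{\bD\setminus I}$. The definitions give
\[
E_k\le C_\e\big(\|\phi_k\|_{H^2(\bD)}+k^2\|\phi_k\|_{H^2(\bD\setminus I)}\big).
\]
So the series \eqref{defN} converges uniformly on the set of solutions. The function $\Om\in C^2$ depends continuously on $g$. Hence $\cN$ is a finite and continuous function of $(g,t,u)$ on that set.

For small $\kappa_0$, Proposition \ref{propapriori} shows that $\cN$ never equals $N_0$. The condition $\cN<N_0$ therefore defines an open and closed set of solutions. By homotopy invariance, its index does not depend on $t$.

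At $t=0$ this set is the single point $w=0$, again by Proposition \ref{propapriori}. The derivative of \eqref{map} at this point is injective. Indeed, for an element of its kernel the non-zero frequencies vanish by Proposition \ref{proplin}, and the zero frequency vanishes by the linearization of \eqref{err0}. So the index is $\pm1$.
\end{proof}

In particular $\Sigma(g)$ is not empty. Theorem \ref{thdisc} now follows from \eqref{global} and \eqref{Om}. \qed

\section{The expanding disc and proof of the main results}\label{sec6}

In this section $\nu$ is small and fixed, and $R\to\infty$. We work with the fields $\nu U_R$ in the variable $X$. They solve the Navier--Stokes equations with viscosity $\nu^2$ and force $\nu^2f$. Let $e_1,e_2$ be the standard basis of $\bR^2$.

\subsection{The limit problem}

For $\lambda>0$ consider
\begin{equation}\label{plane}
(\lambda e_1+v)\cdot\na v+\na p-\nu^2\Dl v=\nu^2f,\qquad \na\cdot v=0\quad\text{in }\bR^2 .
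\end{equation}
Let $\cO_\lambda$ be the Oseen operator, that is, the Leray projection followed by the Fourier multiplier $(|\xi|^2+i\lambda\xi_1/\nu^2)^{-1}$. Put
\[
\mu(\xi_1)=\max\{1,|\nu^2\xi_1|^{-1/5}\},\qquad \beta(\xi_1)=(|\xi_1|+\nu^2\xi_1^2)^{-1/2}.
\]
Let $\cX$ be the space of divergence-free $v\in L^6(\bR^2)$ with $\na v\in L^2$ and
\[
\|v\|_\cX^2=\int\mu(\xi_1)^2\big(|\xi|^2+\nu^{-2}|\xi_1|\big)|\hat v(\xi)|^2\,d\xi<\infty .
\]

\begin{lemma}\label{lemplane}
For each $\Lambda\ge1$ there are $b_0,\nu_0>0$ such that the following holds. If $\nu\le\nu_0$, $\Lambda^{-1}\le\lambda\le\Lambda$ and $\|f\|_{L^1}+\|f\|_{L^2}\le\Lambda$, then \eqref{plane} has exactly one solution $v=V(\lambda,f)$ with $\|v\|_\cX\le b_0$. The map $V$ is real analytic, $V(\lambda,0)=0$ and $\p_fV(\lambda,0)=\cO_\lambda$.
\end{lemma}

\begin{proof}
Let $v_k(X_2)$, $k\in\bR$, be the Fourier transform of $v$ in $X_1$, and put $E_k^2=\|\p_2v_k\|^2+(k^2+\nu^{-2}|k|)\|v_k\|^2$. Then $\|v\|_\cX\approx\|\mu E\|_{L^2(dk)}$. Interpolation and incompressibility give
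\[
\|v_k\|_{L^2}\le\nu\beta(k)E_k,\qquad \|v_k\|_{L^\infty}\ls(\nu\beta(k))^{1/2}E_k,\qquad \|v_k\cdot e_2\|_{L^\infty}\ls\nu\beta(k)|k|^{1/2}E_k .
\]
These are \eqref{w2} and the first bound in \eqref{w3}, with $\e=\nu^2$. The analogue of \eqref{weights} holds with an integral in place of the sum. In particular $\sup_{X_1}\|v\|_{L^2(dX_2)}\ls\nu\|v\|_\cX$. The one-dimensional inequality
\begin{equation}\label{L6}
\|h\|_{L^6}^6\ls\|h\|_{L^2}^4\|h'\|_{L^2}^2
\end{equation}
then gives $\|v\|_{L^6}\ls\|v\|_\cX$, so $\cX$ is complete.

We now repeat \eqref{Tjl}--\eqref{schur} with real frequencies. There is no curvature term, so $\la n\ra$ is replaced by $n$. Also $\beta=\gamma$, so only the cases \eqref{mid1} and \eqref{mid2} occur. Regarding $\mu$ as a Fourier multiplier, we obtain
\[
\nu^{-2}|\la v\cdot\na\tilde v,\mu^2z\ra|\ls\|v\|_\cX\|\tilde v\|_\cX\|z\|_\cX .
\]
The modulus of $|\xi|^2+i\lambda\xi_1/\nu^2$ is comparable to $|\xi|^2+\nu^{-2}|\xi_1|$. By duality,
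\[
\|\cO_\lambda(\nu^{-2}v\cdot\na\tilde v)\|_\cX\le C_\Lambda\|v\|_\cX\|\tilde v\|_\cX .
\]
Splitting the frequencies at $|\xi_1|=1$, as in Lemma \ref{lemforce}, gives $\|\cO_\lambda f\|_\cX\le C_\Lambda\nu^{1/10}$.

A solution of the homogeneous Oseen system in $L^6$ vanishes, because its Fourier transform is supported at the origin. So for $v\in\cX$, \eqref{plane} is equivalent to $v=\cO_\lambda(f-\nu^{-2}v\cdot\na v)$. The lemma follows from the contraction mapping theorem and the analytic implicit function theorem.
\end{proof}

Now take $x_0=-r_0e_2$, so that $x_0^\perp=r_0e_1$, and let $D_R=R(\bD-x_0)$. Consider forces $f$ supported in a fixed ball, and assume
\begin{equation}\label{class}
\|f\|_{L^1}+\|f\|_{L^2}\le\Lambda,\qquad \min\Big\{r_0,\ 1-r_0,\ \int f\cdot e_1\Big\}\ge\Lambda^{-1}.
\end{equation}
For $g$ as in \eqref{scaling},
\[
\Om_g(r)=\frac1{4\pi}\int\Big(\frac1{\max(r,|x|)^2}-1\Big)\,g\cdot x^\perp\,dx .
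\]
Thus \eqref{rankine} holds with an error $O((1-r)/R)$. Hence \eqref{hyp} holds for $\nu\le\nu_0(\Lambda)$ and large $R$, with $d$ and $M$ depending only on $\Lambda$. Let $\Sigma_R(f)$ be the set $\Sigma(g)$, written in the variable $X$.

\begin{lemma}\label{lemlimit}
Let $\nu\le\nu_0(\Lambda)$. Let the forces $f_R$ satisfy \eqref{class} and converge weakly in $L^2$ to $f$ as $R\to\infty$. Let $u_R\in\Sigma_R(f_R)$. Then $\|\na u_R\|_{L^2}$ is bounded, and
\[
u_R\rightharpoonup\lambda e_1+V(\lambda,f)\quad\text{in }H^2_{\rm loc}(\bR^2),\qquad \lambda=\frac{1-r_0^2}{4\pi}\int f\cdot e_1 .
\]
Moreover $V(\lambda,f)$ tends to zero uniformly at infinity.
\end{lemma}

\begin{proof}
In the unit disc we have $u=(\Om+\Theta)x^\perp+w_{\ne}$, with $\cN\ls\nu^{1/10}$. The Dirichlet integral is invariant under dilations, so it is bounded by \eqref{global}. By \eqref{w1}, $|\Theta|\ls\e^{1/5}$ for $r\ge\rho$. By \eqref{Om} and \eqref{rankine}, the field $(\Om+\Theta)x^\perp$ therefore tends to $\lambda e_1$, locally uniformly in $X$.

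The last bound in \eqref{global} gives $\sup_\theta\|w_{\ne}(\cdot,\theta)\|_{L^2(\rho,1)}\ls\e^{1/2}\cN$. We apply \eqref{L6} on each ray and obtain
\[
\int_{r>\rho}|w_{\ne}|^6\,dX=R^2\int_{r>\rho}|w_{\ne}|^6\,dx\ls R^2\e^2\cN^6=\nu^4\cN^6 .
\]
So $u_R$ is bounded in $H^1_{\rm loc}$, and hence in $H^2_{\rm loc}$. Every subsequential limit has the form $\lambda e_1+v$, where $v\in L^6(\bR^2)$, $\na v\in L^2(\bR^2)$, and $v$ solves \eqref{plane}. By interior regularity on unit discs, $v$ is uniformly continuous. So it tends to zero at infinity.

It remains to show that $\|v\|_\cX\ls\nu^{1/10}$, for then $v=V(\lambda,f)$ by Lemma \ref{lemplane}, and the whole family converges. We use the coordinates $R\,(r_0(\theta+\pi/2),\,r_0-r)$, which tend to $X$ locally in $C^1$. In these coordinates $(w_{\ne}^\theta,-w_{\ne}^r)$ is periodic in the first variable and converges locally to $v$. The angular frequency $k$ corresponds to $\xi_1=k/(Rr_0)$, so $\mu_k\approx\mu(\xi_1)$. By \eqref{w1} and \eqref{w2}, with derivatives and integrals taken in $X$,
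\begin{equation}\label{discrete}
\sum_{|k|\ge2}\mu(\xi_1)^2\int\big(|\na w_k|^2+\nu^{-2}|\xi_1||w_k|^2\big)\,dX\ls\cN^2 .
\end{equation}
Let $\psi$ be a test field whose Fourier transform in $X_1$ is smooth and compactly supported in $\{\xi_1\ne0\}\times\bR$. We pair its periodization with $(w_{\ne}^\theta,-w_{\ne}^r)$. The pairing tends to $\la v,\psi\ra$, by the $L^6$ bound and the rapid decay of $\psi$. We estimate it by Parseval's identity and \eqref{discrete}. The resulting sums in $\psi$ are Riemann sums, and in the limit we get
\[
|\la v,\psi\ra|\ls\nu^{1/10}\big\|\nu\mu^{-1}|\xi_1|^{-1/2}\hat\psi\big\|_{L^2}.
\]
In the same way $|\la\p_iv,\psi\ra|\ls\nu^{1/10}\|\mu^{-1}\hat\psi\|_{L^2}$ for $i=1,2$. The bound on $\|v\|_\cX$ follows by duality.
\end{proof}

\subsection{Proof of Theorem \ref{thplane}}
Rotate the axes so that $c=|c|e_1$. The disc $D$ in the theorem is then $\bD-x_0$ with $x_0=-r_0e_2$. Since $\mathcal C$ is compact, \eqref{class} holds with one $\Lambda$ for all $c\in\mathcal C$. By the choice of $r_0$,
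\[
\frac{1-r_0^2}{4\pi}\,F\cdot e_1=|c| .
\]
Choose any $u_R\in\Sigma_R(f)$, which is possible by Proposition \ref{propexist}. Then $U_R=u_R/\nu$ solves \eqref{nsR}, and Lemma \ref{lemlimit} gives the theorem. \qed

\subsection{Proof of Theorem \ref{thext}}
Since there is no force in $\mathcal E$, multiplying the velocity and the viscosity by the same constant preserves the equations. So it suffices to treat one viscosity, which will be $\nu^2$. We look for solutions in the full disc $D_R$ whose force is supported in $K$ and whose trace $\tr u$ on $\p K$ equals $a$. Their restrictions to $D_R\setminus K$ solve the exterior problem.

Fix $f_0\in C_c^\infty(\operatorname{int}K)$ with $\int f_0=e_1$, and put $\lambda_0=1/(16\pi)$. Fix $\Lambda$ much larger than $100+\|f_0\|_{L^1}+\|f_0\|_{L^2}$, and then fix $\nu$ so small that Lemmas \ref{lemplane} and \ref{lemlimit} apply. Constants may now depend on $\nu$. We write $\cO=\cO_{\lambda_0}$.

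\smallskip
{\noindent\bf Step 1. Forces that produce a given trace.}
We construct a bounded linear map $\mathcal P:Y\to L^2(K)$ such that
\begin{equation}\label{rightinv}
\tr\cO\mathcal Ph=h\quad\text{for }h\in Y,\qquad \ell(e_1)>0,\quad\text{where }\ \ell(h):=\int\mathcal Ph\cdot e_1 .
\end{equation}
Let $Y_0$ be the space of fields in $H^{1/2}(\p K)$ with zero flux. An element $\varphi\in Y_0^*$ is a force supported on $\p K$, defined up to a gradient. Let $v=\cO\varphi$. By Plancherel's theorem, $\la\varphi,\tr v\ra=\|\na v\|^2$. Testing the Oseen system with compactly supported divergence-free extensions of elements of $Y_0$ gives $\|\varphi\|_{Y_0^*}\ls\|\na v\|$. By the Lax--Milgram lemma, every $h\in Y_0$ equals $\tr\cO\varphi$ for exactly one $\varphi$.

If $h\in Y$, then $v$ and its pressure belong to $H^2_{\rm loc}(\overline{\mathcal E})$ and $H^1_{\rm loc}(\overline{\mathcal E})$. Inside $K$, we replace the stream function and the pressure by bounded linear $H^3$ and $H^1$ extensions of their exterior values. The new pair solves the Oseen system in $\bR^2$ with a force $\mathcal Ph\in L^2(K)$, and the trace is still $h$. The forces $\mathcal Ph$ and $\varphi$ differ by derivatives of compactly supported functions, so they have the same resultant. For $h=e_1$ this gives $\ell(e_1)=\la\varphi,e_1\ra=\|\na\cO\varphi\|^2>0$.

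\smallskip
{\noindent\bf Step 2. The limiting trace map is locally invertible.}
For $t\in(0,1]$ and small $h\in Y$, define
\[
\lambda(h)=\lambda_0\Big(1+\frac{\ell(h)}t\Big),\qquad 
T_t(h)=\tr\big[\lambda(h)e_1+V(\lambda(h),tf_0+\mathcal Ph)\big].
\]
The field $V(\lambda(h),tf_0+\mathcal Ph)-\cO\mathcal Ph$ solves a Stokes system with a right-hand side in $H^1_{\rm loc}$. So $T_t(h)-h$ is bounded in $H^{5/2}(\p K)$, and the same is true for nearby complex values of $(t,h)$. Hence $T_t$ and $A_t=DT_t(0)$ are compact perturbations of the identity, and $A_t$ is analytic in $t\in(0,1]$. Explicitly,
\[
A_th=L_th+\frac{\lambda_0}t\,\ell(h)\,b_t,\qquad L_t=\tr\p_fV(\lambda_0,tf_0)\mathcal P,\qquad b_t=e_1+\tr\p_\lambda V(\lambda_0,tf_0).
\]
As $t\to0$, we have $L_t\to\mathrm{Id}$ and $b_t\to e_1$. By \eqref{rightinv}, $1+\lambda_0t^{-1}\ell(L_t^{-1}b_t)>0$ for small $t>0$, so $A_t$ is invertible for such $t$.

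By the analytic Fredholm theorem, an analytic family of compact perturbations of the identity that is invertible at one point of an interval is invertible outside a discrete set. So we can fix $t\in[\frac12,1]$ with $A_t$ invertible. Write $T=T_t$. Let $\mathcal H\subset Y$ be a small open ball centred at $0$, such that $T$ is a bi-Lipschitz diffeomorphism near $\overline{\mathcal H}$ and $\lambda(h)\ge\lambda_0/2$ on $\overline{\mathcal H}$. We set
\[
\mathcal U=T(\mathcal H),\qquad 1-r_0^2=\frac1{4t},\qquad D=\bD+r_0e_2 .
\]
With this $r_0$ and $\mathcal H$ small, the forces $f^h=tf_0+\mathcal Ph$, $h\in\overline{\mathcal H}$, satisfy \eqref{class}. The speed that Lemma \ref{lemlimit} assigns to $f^h$ is exactly $\lambda(h)$.

\smallskip
{\noindent\bf Step 3. Convergence of the traces.}
We claim that
\begin{equation}\label{unif}
\sup\big\{\|\tr u-T(h)\|_Y:\ h\in\overline{\mathcal H},\ u\in\Sigma_R(f^h)\big\}\to0\qquad\text{as }R\to\infty .
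\end{equation}
Take sequences $R_n\to\infty$, $h_n\rightharpoonup h$ and $u_n\in\Sigma_{R_n}(f^{h_n})$. By Lemma \ref{lemlimit}, $\tr u_n\rightharpoonup T(h)$. By the uniqueness in Lemma \ref{lemplane}, also $T(h_n)\rightharpoonup T(h)$. As in Step 2, both $\tr u_n-h_n$ and $T(h_n)-h_n$ are bounded in $H^{5/2}(\p K)$. So $\tr u_n-T(h_n)\to0$ strongly in $Y$, which proves \eqref{unif}.

\smallskip
{\noindent\bf Step 4. Exact boundary data.}
Let $a=T(h_*)$ with $h_*\in\mathcal H$. Let $\mathcal W_R$ and $\cS_R$ be the space $\mathcal W$ and the Stokes operator for $D_R$, and put $\Psi(u,h)=\cS_R(f^h-\nu^{-2}u\cdot\na u)$. For $s\in[0,1]$ consider, on $\mathcal W_R\times\overline{\mathcal H}$,
\[
\Phi_s(u,h)=\big(u-\Psi(u,h),\ \ s\tr\Psi(u,h)+(1-s)T(h)-a\big).
\]
This is a compact perturbation of the identity. Indeed, $\tr\cS_R\mathcal P-\mathrm{Id}$ maps $Y$ into $H^{5/2}(\p K)$. Also $\tr\cS_R$ maps $L^4$ into $W^{7/4,4}(\p K)$, which is compactly embedded in $H^{3/2}(\p K)$.

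By Proposition \ref{propexist}, the pairs with $u=\Psi(u,h)$ form two disjoint closed sets: those with $u\in\Sigma_R(f^h)$, and the others. Take a bounded relatively open neighbourhood of the first set whose closure misses the second. On $\p\mathcal H$, the norm $\|T(h)-a\|_Y$ is bounded below. By \eqref{unif}, for large $R$ no zero of $\Phi_s$ in this neighbourhood has $h\in\p\mathcal H$. So the degree of $\Phi_s$ on its interior does not depend on $s$.

At $s=0$ the second equation forces $h=h_*$. We may therefore deform $\Psi(u,h)$ into $\Psi(u,h_*)$ without changing the zeros. By excision and the product formula, the degree is the index of $\Sigma_R(f^{h_*})$ times the index of $T-a$ at $h_*$. It equals $\pm1$.

Hence $\Phi_1$ has a zero $(u_R,h_R)$, with $u_R\in\Sigma_R(f^{h_R})$ and $\tr u_R=a$. By \eqref{unif}, $T(h_R)\to a$, so $h_R\to h_*$. By Lemma \ref{lemlimit}, the fields $u_R$ have bounded Dirichlet integrals and converge in $H^1_{\rm loc}$ to a field that tends to $\lambda(h_*)e_1\ne0$ at infinity. Their restrictions to $D_R\setminus K$ are the required solutions. \qed

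\end{document}
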